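\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\bC}{\mathbf C}
\newcommand{\bO}{\mathbf O}
\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\step}[1]{\medskip\textit{#1}\ }
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
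\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{An Exponential Bound in Brauer's Problem 21 for Principal Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be the number of irreducible characters in the principal $p$-block of
a finite group $G$, and let $|G|_p=p^d$. We prove that $p^d\le C^k$ for an
absolute constant $C$. When $k$ is large in terms of $p$, we prove the
stronger inequality $k\ge pd/C$. The same method gives the conjectured bound
$|G|\le C^{k(G)}$ in Brauer's Problem 3.
\end{abstract}

\maketitle

\section{Introduction}

Brauer's Problem 21 \cite{Bra} calls for a bound on the order of a defect
group of a block $B$ in terms of the number $k(B)$ of its irreducible
characters. A.~Moret\'o, N.~Rizo and A.~A.~Schaeffer Fry \cite{MRS} found such
a bound for principal blocks, and X.~Fan \cite{Fan} has recently found one for
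all blocks. Both bounds are at least doubly exponential, and \cite{MRS} asks
for asymptotically good ones. Our main result is a simply exponential bound
for the principal block $B_0(G)$, whose base tends to $1$ as $p$ grows,
provided that the block is large.

\begin{thml}\label{thmA}
There is an absolute constant $C$ with the following property. Let $G$ be a
finite group, let $|G|_p=p^d$, and let $k=k(B_0(G))$. Then
\begin{enumerate}
\item[(a)] $p^d\le C^k$;
\item[(b)] $d\le Ck/p$ if $k\ge 2^{2^{Cp}}$.
\end{enumerate}
\end{thml}

A group with a self-centralizing normal $p$-subgroup has only one $p$-block.
Theorem \ref{thmA} therefore contains the hard case of Brauer's Problem 3, on
the growth of the class number $k(G)$. L.~Pyber \cite{Pyb} proved that
$k(G)\ge c\log|G|/(\log\log|G|)^8$. The exponent was lowered to $7$ by
T.~M.~Keller \cite{Kel}, who obtained the exponent $1$ for solvable groups,
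and to $3+\epsilon$ by B.~Baumeister, A.~Mar\'oti and H.~P.~Tong-Viet
\cite{BMT}. These papers record the conjecture that the denominator can be
removed, and our proof confirms it.

\begin{thml}\label{thmB}
There is an absolute constant $C$ such that $|G|\le C^{k(G)}$ for every finite
group $G$.
\end{thml}

The closest earlier work is A.~Jaikin-Zapirain's superlogarithmic bound for
nilpotent groups \cite{Jai}. We take from it the idea of counting fixed points
on abelian sections with weights given by element orders. On a section of
exponent $p^m$ this count loses a factor $m$. We recover that factor by an
approximate form of V.~A.~Kreknin's argument on regular automorphisms of Lie
rings \cite{Kre}, in the spirit of coclass theory \cite{SZ}. The proofs depend
on the classification of finite simple groups.

In Section \ref{sec:simple} we reduce to groups with a large normal
$p$-subgroup. Sections \ref{sec:linear}--\ref{sec:lie} provide three
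independent tools, which are combined in Section \ref{sec:main}. We deduce
Theorems \ref{thmA} and \ref{thmB} in Section \ref{sec:proofs}.

\medskip

Logarithms are to base $2$, and the constants in $\ll$ and $O(\cdot)$ are
absolute. We write $k_p(G)$ and $k_{p'}(G)$ for the numbers of classes of
$p$-elements and of $p'$-elements, and $\EE$ for the average over $x\in G$.
A \emph{$G$-section} is a quotient $V=A/B$ of normal subgroups of $G$, and
$\ell(V)$ is its number of chief factors. Abelian sections are written
additively. If $W$ is a $G$-section of $V$, then
\begin{equation}\label{eq:basic}
k(G)=\EE|\bC_G(x)|,\qquad
|\bC_W(x)|\le|\bC_V(x)|\le|\bC_G(x)|/o(xA).
\end{equation}

\section{Almost simple groups and a reduction}\label{sec:simple}

We use that $p\le k(B_0(G))^2$ if $p$ divides $|G|$ \cite{HSF}, and that
$k_p(G)\le k(B_0(G))$ \cite[Section 2]{MRS}. If $N\trianglelefteq G$, then
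$\Irr(B_0(G/N))\subseteq\Irr(B_0(G))$, and each character in $B_0(N)$ lies
under one in $B_0(G)$ \cite[Chapter 9]{Nav}.

\begin{prop}\label{prop:simple}
Let $A$ be almost simple with socle $S$ of order divisible by $p$. Suppose
that $p$, $k_p(A)$ and the number of $\Aut(S)$-orbits on $\Irr(B_0(S))$ are
all at most $k$. Then $\log|S|_p\ll(\log k)^3$.
\end{prop}

\begin{proof}
We may ignore finitely many $S$. The facts on blocks and Sylow subgroups
below are collected in \cite[Section 2]{MRS}; see also
\cite[Theorem 4.10.2]{GLS}. The partition function satisfies
$\log\pi(w)\gg\sqrt w$ for $w\ge2$.

If $S$ is alternating of degree $n$ and $w=\lfloor n/p\rfloor$, then
$2k\ge\pi(w)$ and $|S|_p\le p^{2w}$. If $S$ has rank $r$ over a field of order
$q$ and characteristic $p$, then $k\gg q^r/(r^2\log q)$ and
$\log|S|_p\ll r^2\log q$. Both cases follow.

Now let $S$ be of Lie type in another characteristic, with adjoint algebraic
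group $\mathbf G$. For classical $S$, let $w$ be the weight of the principal
block if $p$ is odd, and the rank if $p=2$. For exceptional $S$, let $w=1$.
Then $\dim\mathbf G\ll p^2w^2$, and a Sylow $p$-subgroup has an abelian normal
subgroup of rank $O(w)$ and index $p^{O(w)}$. The block $B_0(S)$ contains
$\gg\pi(w-1)$ unipotent characters, in $\Aut(S)$-orbits of bounded length.
Hence $w\ll(\log k)^2$, and it remains to show that every $p$-element
$x\in S$ has order $k^{O(1)}$.

Let $A_0$ be the group of inner-diagonal automorphisms in $A$. As $A/A_0$ has
a cyclic normal subgroup of index at most $6$, we have
$|A:A_0|_p\ll k_p(A)\le k$. The automorphisms of $\langle x\rangle$ induced by
$A_0$ act semiregularly on the eigenvalues of $\operatorname{Ad}x$ of order
$o(x)$, so there are at most $\dim\mathbf G$ of them. Thus $A$ induces
$k^{O(1)}$ automorphisms of $\langle x\rangle$. The generators of
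$\langle x\rangle$ lie in at most $k$ classes of $A$, so $o(x)\le k^{O(1)}$.
\end{proof}

\begin{prop}\label{prop:red}
Let $k=k(B_0(G))$, where $p$ divides $|G|$. There is $O\trianglelefteq G$ such
that $\bF^*(G/O)$ is a $p$-group, $k(G/O)\le k$, and
$\log|O|_p\ll\sqrt k(\log k)^3$.
\end{prop}

\begin{proof}
Put $G_1=G/\bO_{p'}(G)$. Given $G_i$, let $E_i$ be the product of its $t_i$
components, and let $G_{i+1}$ be $G_i/E_i$ modulo its largest normal
$p'$-subgroup. The sequence ends in a group $G/O$ whose generalized Fitting
subgroup is a $p$-group. This group has one $p$-block, so $k(G/O)\le k$. Put
$\bar E_i=E_i/\bZ(E_i)$. The known Schur multipliers give
$|E_i|_p\le|\bar E_i|_p^2$.

Let $S$ be a simple factor of $\bar E_1$; its order is divisible by $p$. If
the nontrivial characters in $B_0(S)$ all had degree $\delta$, block
orthogonality at a nontrivial $p$-element would make $1/\delta$ an algebraic
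integer. So $\Aut(S)$ has at least three orbits on $\Irr(B_0(S))$. Counting
how often each orbit occurs in a character of $B_0(\bar E_1)$ gives
$k\ge\binom{t_1+2}2$. The normalizer of $S$ has index at most $t_1$, so it has
at most $t_1k$ classes of $p$-elements. By Proposition \ref{prop:simple},
$\log|\bar E_1|_p\ll\sqrt k(\log k)^3$.

The group $\bC_{G_i}(E_i)/\bZ(E_i)$ has no components and no nontrivial normal
$p'$-subgroup. It therefore embeds as a normal subgroup of $G_{i+1}$ that
meets $E_{i+1}$ centrally. So $\bar E_{i+1}$ is a section of $\Out(E_i)$, and
by Schreier's conjecture a section of the symmetric group of degree $t_i$.
This gives $4^{t_{i+1}}\le2^{t_i}$ and $\log|\bar E_{i+1}|_p\le t_i$. Summing
over $i$ completes the proof.
\end{proof}

\begin{lem}\label{lem:top}
If $k(G)\le k$ and $k$ is large, then $\log|G:\bF(G)|\le(\log k)^5$.
\end{lem}

\begin{proof}
Let $R$ be the solvable radical. By \cite[Theorem 2.1]{BMT},
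$\log|G:R|\ll(\log k)^4$. By \cite[Theorem B]{Kel},
$\log|R:\Phi(R)|\ll\log k(R)$. Now use $k(R)\le k|G:R|$ and
$\Phi(R)\le\bF(G)$.
\end{proof}

\section{Linear groups with few orbits}\label{sec:linear}

If $G$ acts on a $p$-group $V$, let $k^*(V)$ be the number of $G$-orbits on
pairs $(s,v)$ with $s$ a $p'$-element and $1\ne v\in\bC_V(s)$. This is the sum
of the numbers $k_{p'}(G_v)$ over the nontrivial orbits. It does not increase
when $G$ is replaced by its image in $\Aut(V)$. By coprime action,
$k^*(V)\ge k^*(W)+k^*(V/W)$ for $G$-invariant $W\trianglelefteq V$, and
$k^*(V)\le k(G)$ for a $G$-section. The inequality
$k_{p'}(G)\le|G:G_v|k_{p'}(G_v)$ gives
\begin{equation}\label{eq:kstar}
k_{p'}(G)\le|V|\,k^*(V)\qquad(V\neq1).
\end{equation}
We will also use that if a $p'$-element has an eigenvalue of order $o$ on a
module $U$, then its powers meet at least $o/\dim U$ classes.

The next result should be compared with S.~Seager's theorem on solvable linear
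groups with few orbits \cite{Sea}. Put $c=1/1000$.

\begin{thm}\label{thm:linear}
Let $H\le\GL(U)$ be irreducible over $\FF_p$, let $q=|U|$ and
$\lambda=\log q$. Suppose that $\lambda$ is large and
$\log k^*(U)\le\lambda^c$. Then $H$ has a normal subgroup $X$ such that one of
the following holds.
\begin{enumerate}
\item[(i)] $H\le\Gamma\mathrm L_1(q)$, $X=H\cap\GL_1(q)$ and
$|X|=q^{1-o(1)}$.
\item[(ii)] $X$ is $\SL_2(q^{1/2})$ or $\mathrm{Sz}(q^{1/4})$, $U$ is its
natural module, and $H/X$ is metacyclic of order at most $\lambda^2k^*(U)$.
\end{enumerate}
In particular $|H|\le q^{8/5}$, and $X$ has a $p'$-element with an eigenvalue
of order at least $q^{1/5}$.
\end{thm}

\begin{proof}
In Steps 1 and 2 we assume only that $\log k^*(U)\le\lambda^{2c}$.

\step{Step 1. Alternating degrees and Lie ranks of composition factors are at
most $t=\lambda^{1/100}$.}
Suppose that $H$ involves $C_N\times C_N$, where $N$ is a product of $j$
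distinct odd primes other than $p$. A minimal subgroup with this quotient is
nilpotent with noncyclic Sylow subgroups, so $H$ contains $C_N\times C_N$. The
kernel of this subgroup on an irreducible constituent contains $C_N$. Counting
element orders gives $2^j\le k^*(U)$. An alternating group of degree $n$, or a
classical group of rank $n$, involves such a group with $j\gg n^{1/3}$ when
$n$ is large.

\step{Step 2. The primitive case.}
We use the standard structure of primitive linear groups (see
\cite[Section 9]{GMP}). A maximal abelian normal subgroup $Z$ is cyclic, there
are at most $\log\lambda$ components, and their product with $Z$ has index
$2^{O((\log\lambda)^2)}$. Let $X$ be the product of $Z$ and the components
$L_i$ with $\log|L_i|\ge\lambda^{1/10}$. As $H$ has at most $k^*(U)+1$ orbits,
$|X|\ge q^{1-o(1)}$. If $X=Z$, then $U$ has dimension $1$ over the field
$\FF_p[Z]$, and (i) holds.

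Otherwise each $L_i$ is of Lie type over a field of order $q_i$, with
$\log q_i\ge\lambda^{1/15}$ by Step 1. Its characteristic is $p$, since
nontrivial projective representations in other characteristics have degree at
least $(q_i-1)/2$ \cite{LS}. Let $A$ be the product of $Z$ and maximal tori of
the $L_i$. An $H$-class in $X$ is a union of $2^{O((\log\lambda)^2)}$
classes of $X$, and fusion in a torus is controlled by the Weyl group. So an
$H$-class meets $A$ in at most $2^{\lambda^{1/25}}$ elements. Hence
\begin{equation}\label{eq:torus}
\log|A_u|\le\lambda^{1/20}\qquad(0\ne u\in U).
\end{equation}
In particular $A$ contains no $C_o\times C_o$ with $\log o>\lambda^{1/20}$.
This leaves the types $A_1$, ${}^2B_2$ and ${}^2G_2$. For these
$|L_i|\le q_i^{h_i}$ with $h_i=3,5,7$, and the least degrees of nontrivial
modules are $2,4,7$.

Let $U'$ be an irreducible $X$-constituent, with endomorphism field $\FF_Q$,
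and write $q=Q^\nu$. A Sylow $p$-subgroup of $X$ fixes exactly one
$\FF_Q$-line of $U'$ pointwise. Applying \eqref{eq:torus} to this line, with
maximally split tori, gives $|Z|\prod q_i\le Qq^{o(1)}$. Thus
$\nu\le\max h_i$. As $U'$ is a tensor product over the components, there is
only one $L_i$, and $U=U'$. The modules of degree $3$ for $A_1$ and $7$ for
${}^2G_2$ have a zero weight, against \eqref{eq:torus}. So $U$ is a natural
module for $\SL_2(q_1)$ or $\mathrm{Sz}(q_1)$ over $\FF_Q\supseteq\FF_{q_1}$,
and $Q^{\nu-1}\le q_1^{h_1-1}q^{o(1)}$. Then $Q=q_1$, or else $\nu=2$,
$Q=q_1^2$ and $|Z|\ge q_1^{1-o(1)}$. In the second case $|Z|$ shares a divisor
larger than $q_1^{1/3}$ with $q_1-1$ or $q_1+1$, and some $A$ contains a
forbidden $C_o\times C_o$.

So $Q=q_1$, and $H/L_1$ is an extension of a cyclic $p'$-group by a cyclic
group of order at most $\lambda$. The group $L_1$ is transitive on the nonzero
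vectors $u$ that are fixed by one of its Sylow $p$-subgroups. Thus $H=L_1H_u$
and $k^*(U)\ge k_{p'}(H/L_1)\ge|H:L_1|/\lambda^2$. So (ii) holds for $L_1$.

\step{Step 3. $H$ is primitive.}
Suppose that $U=U_1\oplus\dots\oplus U_n$ with $n\ge2$, where the stabilizer
of $U_1$ is primitive on it. A permutation group of degree $n$ with no
alternating composition factor of degree above $t$ has at least $2^{an/t}$
orbits on subsets, with $a>0$ absolute \cite{BP}. So $n\le\lambda^{1/2}$, and
Step 2 applies to each $U_i$.

Let $K$ be the subgroup that stabilizes both $U_1$ and $U_2$. It has at most
$n^2(k^*(U)+1)$ orbits on $U_1\oplus U_2$. So $\bC_K(U_1)$ induces on $U_2$ a
group of order at least $|U_1|^{2-8/5-o(1)}$. This group is normal in a
subgroup of index at most $n$ of a group of type (i) or (ii). It therefore has
a $p'$-element with an eigenvalue of order at least $|U_1|^{1/5}$. This gives
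$k^*(U)\ge|U_1|^{1/5}/\lambda$, a contradiction.
\end{proof}

\section{Counting commuting pairs}\label{sec:count}

The following argument is essentially that of \cite{Jai}.

\begin{lem}\label{lem:exp}
If $A$ is an abelian $G$-section of $p$-power order and $j\ge1$, then
$\ell(A)\le2j\,\ell(A/pA)+8k(G)/p^j$.
\end{lem}

\begin{proof}
The numbers $\ell(p^iA/p^{i+1}A)$ do not increase with $i$. So it suffices to
show that $\ell(p^{2j-1}A/p^{2j}A)\le2k(G)/p^j$ for all $j$. We may assume
that $A\trianglelefteq G$ and $p^{2j}A=0$. Let $\Omega$ be the kernel of $p^j$
on $A$. If $p^{2j-1}u\ne0$, then $v=p^ju\in\Omega$, and $u\Omega$ is central
of order $p^j$ in $\bC_G(v)/\Omega$. So at least half of the elements of
$\bC_G(v)/\Omega$ have order at least $p^j$. Such elements $v$ lie in at least
$\ell(p^{2j-1}A)$ orbits. By \eqref{eq:basic},
\[
k(G)\ge\EE\bigl(|\bC_\Omega(x)|\,o(x\Omega)\bigr)\ge\ell(p^{2j-1}A)\,p^j/2.
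\qedhere
\]
\end{proof}

Let $E$ be an elementary abelian $G$-section of $p$-power order, with a fixed
chief series $E=E_1>\dots>E_{\ell+1}=0$ and factors $U_b=E_b/E_{b+1}$. A
\emph{window} is a section $E_b/E_{b'+1}$ with $b\le b'$. If $v$ lies in a
window $W$ and $\mathcal S$ is a union of classes of $G$, then
\begin{equation}\label{eq:burn}
\EE\bigl(1_{\mathcal S}(x)\,|v^G\cap\bC_W(x)|\bigr)=|\mathcal S\cap G_v|/|G_v|.
\end{equation}
Write $s=x_{p'}$. If $x_p^{p^a}$ centralizes $E$, then $(x-1)^{p^a}$ vanishes
on $\bC_E(s)$. Hence
\begin{equation}\label{eq:jordan}
\dim\bC_E(s)\le p^a\dim\bC_E(x).
\end{equation}

\begin{lem}\label{lem:crude}
Let $B\ge2$ be an integer such that $k_{p'}(G)\le B$, $\dim U_b\le B$ for all
$b$, and $\ell\ge B^{10}$. Then $k(G)\gg\ell\log\ell/\log B$.
\end{lem}

\begin{proof}
Put $f(s)=\dim\bC_E(s)$, and call $s$ sparse if $f(s)\le\ell/(2B)$. For at
least $\ell/2$ indices $b$, no sparse element fixes a nonzero vector of $U_b$.
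For each $j\ge1$ with $N=B^{5j}\le\sqrt\ell$, cut $E$ into $N$ windows $W$ of
dimension at most $2\dim E/N$. Put $\Sigma_j(x)=\sum_W(|\bC_W(x)|-1)$ if
$x_{p'}$ is not sparse, and $\Sigma_j(x)=0$ otherwise. By \eqref{eq:burn},
$\EE\Sigma_j\ge\ell/2$. So it suffices to show that
$\sum_j\Sigma_j(x)\ll|\bC_G(x)|$.

Let $s=x_{p'}$ be not sparse, and let $\delta=\dim\bC_E(x)$. By
\eqref{eq:basic} and \eqref{eq:jordan}, $|\bC_G(x)|\ge p^\delta f(s)/\delta$.
Since $\Sigma_j(x)\le Np^\delta$, the terms with $N\le f(s)/\delta$ contribute
at most $2|\bC_G(x)|$. If $N\ge4\dim E/\delta$, then $\delta\ge4\sqrt\ell$ and
$\Sigma_j(x)\le Np^{\delta/2}$, so these terms contribute at most $p^\delta$.
At most two values of $j$ remain. For them, use $p^y-1\le p^\delta y/\delta$
for $0\le y\le\delta$, together with $\sum_W\dim\bC_W(x)\le f(s)$, to get
$\Sigma_j(x)\le|\bC_G(x)|$.
\end{proof}

\section{An approximate form of Kreknin's theorem}\label{sec:lie}

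Let $A=A^1\oplus A^2\oplus A^3$ be a finite-dimensional Lie algebra over
$\FF_p$ with $[A^i,A^j]\le A^{i+j}$, where $A^j=0$ for $j>3$. Suppose that it
has a further grading by $\ZZ/p\times Z$, with $Z$ an abelian group. The words
\emph{graded} and \emph{homogeneous} refer to this grading, and the
\emph{residue} is the degree in $\ZZ/p=\{0,\dots,p-1\}$. Let
$\phi\colon A^j\to A^{j+1}$ ($j=1,2$) be graded linear maps with
$[a,\phi b]=\phi[a,b]$ for $a,b\in A^1$.

\begin{lem}\label{lem:kreknin}
Suppose that the kernels and cokernels of $\phi$, and the part of $A^1$ of
residue $0$, have dimension at most $\delta$. Let $K\ge3p$. Suppose that every
graded subspace $\cM\le A^1$ contains a set $U$ of at most $p$ homogeneous
elements with $\codim_{A^2}[U,A^1]\le K(\mu+\delta)$, where $\mu=\codim\cM$.
Then $\dim A^2\le(2K)^{4^{p-1}}\delta$.
\end{lem}

\begin{proof}
Put $K_i=(2K)^{4^{i-1}}$. We show for $1\le i\le p$ that every graded $\cM$
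contains a set $U$ of at most $K_i$ homogeneous elements, of residues at least
$i$, with $\codim[U,A^1]\le K_i(\mu+\delta)$. For $i=p$ the set is empty, and
$\cM=A^1$ gives the lemma. For $i=1$, apply the hypothesis after deleting the
part of $\cM$ of residue $0$.

Assume the statement for $i$, and let $U'\subseteq\cM$ be the set that it
provides. Let $B$ be the part of residue $i$ of $\sum_a[a,\cM]$, where $a$
runs over the elements of $U'$ of residue greater than $i$. It has codimension
at most $2K_i(\mu+\delta)$ in the corresponding part of $A^2$. Intersect the
part of $\cM$ of residue $i$ with $\phi^{-1}(B)$, and apply the statement to
the resulting graded subspace. We obtain $U''$ with
$\codim[U'',A^1]\le3K_i^2(\mu+\delta)$.

For each $u\in U''$ of residue $i$ we have $\phi u=\sum_a[a,b_a]$ with
$b_a\in\cM$ homogeneous. If $a$ has residue $i'>i$, then $b_a$ has residue
$p+i-i'>i$. Let $U$ consist of all the $b_a$ and the elements of $U'\cup U''$
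of residue greater than $i$. Then $|U|\le2K_i^2$. The $z\in A^1$ with
$[U,z]\subseteq\phi A^1$ form a subspace of codimension at most
$2K_i^2\delta$. For such $z$,
\[
\phi[u,z]=\sum_a\bigl([a,[b_a,z]]-[b_a,[a,z]]\bigr)\in\phi[U,A^1].
\]
Hence
$\codim[U,A^1]\le3K_i^2(\mu+\delta)+2K_i^3\delta+\delta\le K_i^4(\mu+\delta)$.
\end{proof}

We apply this to groups with the following kind of filtration.

\begin{cond}\label{cond}
There are integers $r\ge3$ and $M\ge10r$, reals $d>0$ and $0<\epsilon<1$, and
a decreasing family of normal $p$-subgroups $\Gamma_s$ of $G$, for real
$s\ge M-1$, such that for $s,t\le4M$:
\begin{enumerate}
\item[(a)] $[\Gamma_s,\Gamma_t]\le\Gamma_{s+t}$ and
$\Gamma_s^p\le\Gamma_{s+1}$;
\item[(b)] $\bigl|\log_p|G:\Gamma_s|-sd\bigr|$ and
$\log_p|\Gamma_{s+1}:\Gamma_s^p|$ are at most $\epsilon d/M$;
\item[(c)] if a subgroup of $\Gamma_s$ has image of order greater than
$p^{\epsilon d}$ in $\Gamma_s/\Gamma_t$, then it contains an element $u$ with
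$\log_p|\bC_G(u)|\le(t+\epsilon)d$.
\end{enumerate}
\end{cond}

Assume Condition \ref{cond}. Fix a multiple $N\ge1/\epsilon$ of $p-1$, and put
$\cG_s=\Gamma_s/\Gamma_{s+r}$ for $s\in\frac1N\ZZ$. Inclusions, the map
$g\mapsto g^{-p}$, and commutators induce $G$-equivariant maps
\[
\iota\colon\cG_s\to\cG_{s-1/N},\qquad
\pi\colon\cG_s\to\cG_{s+1},\qquad
[\ ,\ ]\colon\cG_s\times\cG_t\to\cG_{s+t}.
\]
The bracket is a Lie bracket, it is bilinear over the commuting maps $\iota$
and $\pi$, and $\iota^N\pi=-p$. For $j=1,2,3$ put
\[
L^j=\bigoplus_{jM-1<s\le jM}\cG_s,\qquad L=L^1.
\]
Whenever an operation lands below the required range of degrees, we follow it
by $\pi$. Then $L^1\oplus L^2\oplus L^3$ is a Lie algebra over
$\ZZ_p[\iota]/(\iota^N+p)$. The subring generated by $\iota^{N/(p-1)}$ is
$\ZZ_p[\zeta]$, with $\zeta$ a primitive $p$th root of unity. Put
$\phi=\pi^M\colon L^j\to L^{j+1}$.

Call a group \emph{negligible} if its $\ZZ$-length is $O(\epsilon Nd)$. By
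(b), the maps $\phi$ and $p\colon L/pL\to pL/p^2L$ have negligible kernels and
cokernels. Moreover, for $\eta\in\frac1N\ZZ$ with $0\le\eta\le2$, the group
$\bigl(\bigoplus_s\Gamma_{s+\eta}/\Gamma_{s+r}\bigr)/\iota^{\eta N}L$ is
negligible. For $y\in G$ and $a\ge0$, define $\theta(y,a)$ so that the kernel
of $p^a(y-1)$ on $L$ has image of dimension $\theta(y,a)Nd$ in $L/pL$.

\begin{prop}\label{prop:fixed}
There is an absolute constant $C_0$ with the following property. Let
$0<\theta\le\min(1,\theta(y^p,a))$ and $\theta'=(\theta/(C_0p^3r))^{4^p}$. If
$\epsilon\le\theta'$, then $\theta(y,a+2)\ge\theta'$.
\end{prop}

\begin{proof}
Let $F^j_i$ be the kernel of $p^{a+2}(y-\zeta^i)$ on $L^j$. Let $A^j_i$ be its
image in $L^j/pL^j$, and let $A^j$ be the external direct sum of the $A^j_i$
over $i\in\ZZ/p$. We are in the setting of Lemma \ref{lem:kreknin}, with $Z$
recording $s$ modulo $\frac1{p-1}\ZZ$. We may take
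$\delta=(\theta(y,a+2)+O(p\epsilon))Nd$.

\step{Step 1. Let $0<\eta\le1$ with $\eta N\in\ZZ$. Some $F^1_i$ has image of
dimension at least $\eta\theta Nd/(6p)$ in $L/\iota^{\eta N}L$.}
We have $pv=\sum_i\sum_{l=0}^{p-1}\zeta^{-il}y^lv$. If $p^a(y^p-1)v=0$, the
$i$th term is killed by $p^a(y-\zeta^i)$. So, for some $i$, the kernel $F$ of
$p^a(y-\zeta^i)$ has image of length at least $\theta Nd/(2p)$ in
$L/p^2L=L/\iota^{2N}L$. Hence for some $b<2N$ the group
$(F\cap\iota^bL)/(F\cap\iota^{b+\eta N}L)$ has length at least
$\eta\theta Nd/(6p)$. The preimage of $F$ under $\iota^b$ lies in $F^1_i$, and
this proves the claim. Taking $\eta=1$ gives $\dim A^2\ge\theta Nd/(7p)$.

\step{Step 2. The last hypothesis of Lemma \ref{lem:kreknin} holds with
$K=O(p^3r/\theta)$.}
Let $\cM\le A^1$ be graded of codimension $\mu Nd$. Choose
$\eta\in\frac1N\ZZ$ of size $C_1p^2(\mu+\epsilon)/\theta$, with $C_1$ a large
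constant. If $\eta>1$, the empty set will do. Otherwise let $B$ and $B'$ be
the images of $A^1$ and $\cM$ under the summation map to $L/pL$.

For a $(p-1)$th root of unity $\xi\in\ZZ_p$, multiplying each $\cG_s$ by
$\xi^{\lfloor(p-1)s\rfloor}$ is semilinear over $\ZZ_p[\zeta]$ and commutes
with $y$. So it permutes the $F^1_i$. Hence $B$ is the direct sum of its
intersections $B_s$ with the groups $\cG_s/p\cG_s$. As $B'$ is $Z$-graded,
$\sum_s\dim B_s/(B_s\cap B')\le p\mu Nd$. By Step 1, some $B_s\cap B'$ has
image of dimension greater than $\epsilon d$ in $\Gamma_s/\Gamma_{s+\eta}$. By
(c), it contains the image of some $u\in\Gamma_s$ with
$\log_p|\bC_G(u)|\le(s+\eta+\epsilon)d$. Write this image as $\sum_i\bar u_i$,
where $\bar u_i\in\cM$ is homogeneous and is the image of $u_i\in F^1_i$.

For $M-1<t\le M$, the centralizer of $u$ in $\Gamma_t/\Gamma_{s+t+1}$ has
order at most $|\bC_G(u)|$ and contains $\Gamma_{t+1}/\Gamma_{s+t+1}$. By (b),
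the kernel and cokernel of
\[
\ad u\colon\Gamma_t/\Gamma_{t+1}\to\Gamma_{s+t}/\Gamma_{s+t+1}
\]
have dimension $O(\eta d)$. So $\ad u\colon L^1/pL^1\to L^2/pL^2$ has cokernel
of dimension $O(\eta Nd)$.

Let $R=\ZZ[X]/(p^r,X^p-1)$, a local ring of length $pr$, and consider
\[
T=\sum_i\ad(u_i)X^i\colon L^1\otimes R\to L^2\otimes R.
\]
Modulo the maximal ideal, $T$ is $\ad u$. By Nakayama's lemma its cokernel has
length $O(pr\eta Nd)$, and comparing orders gives the same bound for its
kernel. Now restrict $T$ to
$\bigoplus_iF^1_iX^i\to\bigoplus_iF^2_iX^i$. The lengths of these two groups
differ by $O(p\epsilon Nd)$, as one sees from $\phi$. So the restriction also
has cokernel of length $O(pr\eta Nd)$. The set $U=\{\bar u_i\}$ is therefore
as required.

\medskip
Lemma \ref{lem:kreknin} now gives
$\theta/(7p)\le(2K)^{4^{p-1}}(\theta(y,a+2)+O(p\epsilon))$. The result follows
if $C_0$ is large enough.
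\end{proof}

\section{Groups with a large normal $p$-subgroup}\label{sec:main}

\begin{thm}\label{thm:main}
There is an absolute constant $\eta_0>0$ with the following property. Let $k$
be large, let $k(G)\le k$, and let $P$ be a normal $p$-subgroup of $G$ with
$\log|G:P|\le(\log k)^5$. Then $\log|P|\ll k$. If $p\le\eta_0\log\log k$, then
$\log|P|\ll k(\log p)/p$.
\end{thm}

\begin{proof}
We may assume that $\log|P|\ge k/\log\log k$. Let $P=P_1>P_2>\cdots$ be the
lower central series. It has length at most $k$, and counting orbits gives
$\log|P_j:P_{j+1}|\le(\log k)^6$.

Put $\alpha=c/4$ and $\Lambda=2^{(\log k)^\alpha}$. Call a chief factor $U$ in
$P$ \emph{good} if $k^*(U)\le\Lambda$, and \emph{very good} if
$k^*(U)\le(\log k)^{20}$. In any chief series, at most $k/\Lambda$ factors are
not good, and at most $k/(\log k)^{20}$ are not very good. Call a number
\emph{small} if it is $(\log k)^{O(1)}$.

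\step{Step 1. Some very good factor $U_0$ has $\log|U_0|\ge(\log k)^{1/3}$.}
Suppose not. Then $\ell(P)\gg k/((\log k)^{1/3}\log\log k)$, and
$k_{p'}(G)\le B:=\lceil4^{(\log k)^{1/3}}\rceil$ by \eqref{eq:kstar}. The
factors $P_j/P_{j+1}$ with $j\le k/(\log k)^7$ have total length at most
$k/\log k$. The others are covered by $O(\log\log k)$ abelian sections
$P_j/P_{2j}$. Lemma \ref{lem:exp}, with $p^j\ge\log k$, now gives an
elementary abelian section of length $\gg\ell(P)/(\log\log k)^2$. By Lemma
\ref{lem:crude}, $k\gg k(\log k)^{1/3}/(\log\log k)^3$, which is absurd.

\medskip
Put $q=|U_0|$. Let $C$ be the intersection of the centralizers of the good
factors, and let $\bar G=G/C$.

\step{Step 2. All good factors have order $q\le k^6$, and $|\bar G|\le q^{7/4}$.
Each very good factor contains a vector $u\ne0$ such that $\bar G_u$ has a
normal $p$-subgroup $R_u$ of small index. The $p'$-elements of all these
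groups $\bar G_u$ lie in a small number of classes of $\bar G$.}

By Theorem \ref{thm:linear} for $U_0$, we have $k_{p'}(G)\ge q^{1/6}$. So
$q\le k^6$, and \eqref{eq:kstar} gives $|U|\ge q^{1/7}$ for every good $U$.
Thus Theorem \ref{thm:linear} applies to $H_U=G/\bC_G(U)$, and provides a
subgroup $X_U$.

Let $U$ and $U'$ be good. The group $\bC_G(U)$ induces a normal subgroup $Y$
of $H_{U'}$, whose $p'$-elements have eigenvalues of order at most
$k^*(U)\dim U'$. Then $Y$ centralizes $X_{U'}$. Indeed, otherwise
$[X_{U'},Y]\le Y$ has order at least $|X_{U'}|/|U'|^{1/2}$ in type (i), and
equals $X_{U'}$ in type (ii). So $Y$ is a cyclic group of scalars of order at
most $k^*(U)\dim U'$.

The group $G/\bC_G(U)\bC_G(U')$ is thus a quotient of both $H_U$ and $H_{U'}$
by cyclic subgroups of order $q^{o(1)}$. So the two types agree. In type (ii),
the nonabelian composition factor shows that $|U|=|U'|$. In type (i), the
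images of $X_U$ and $X_{U'}$ intersect in a group of order
$\max(|U|,|U'|)^{1-o(1)}$. This order divides $|U|-1$ and $|U'|-1$, and again
$|U|=|U'|$.

Let $U$ be very good and $Y_U=\bC_G(U)/C$. This is an abelian $p'$-group
embedded in a product of groups of scalars. So $H_U$ acts on it through an
abelian quotient of exponent dividing $\log_pq$, which is $2$-generated. As
there are at most $k^*(U)$ orbits, $|Y_U|$ is small. This bounds $|\bar G|$.

In type (i) put $R=1$. In type (ii) let $R$ be a Sylow $p$-subgroup of the
last term of the derived series of $\bar G$, a term which centralizes $Y_U$.
Choose $u\ne0$ fixed by $R$, and put $R_u=R$. The stabilizer of $u$ in $X_U$
is the image of $R$. So $R$ is normal of small index in $\bar G_u$.

The $p'$-elements of $\bar G_u$ therefore have small order. They lie in
$\mathbf N_{\bar G}(R)$, where their classes are determined modulo $R$. The
group $\mathbf N_{\bar G}(R)/RY_{U_0}$ has a cyclic normal subgroup $T$ of
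small index. If a coset $gT$ has order $o$, each fibre of $h\mapsto h^o$ on
$gT$ consists of at most $o$ classes under $T$. Indeed, the kernel of the norm
modulo $[T,g]$ is cyclic and killed by $o$. As $T$ has a small number of
elements of small order, the last assertion follows.

\medskip
Fix a small number $D\ge(\log k)^{20}$ that bounds all the small numbers
above. Refine the lower central series to a chief series
$P=N_0>N_1>\dots>N_n=1$, with $N_i=P$ for $i<0$ and $N_i=1$ for $i>n$. Then
$n\ge k/(\log k)^2$. Put $\Delta=\lceil n\Lambda^{-1/2}\rceil$. By Step 2,
\begin{equation}\label{eq:index}
\log|G:N_i|=i\log q+O(\Delta)\quad(0\le i\le n),\qquad \log|P|\le7n\log k.
\end{equation}
Say that $i$ is \emph{regular} if $N_i\setminus N_{i+1}$ consists of at most
$\sqrt k$ classes and $k^*(P_j/P_{j+2})\le\Lambda$, where
$P_{j+1}<N_i\le P_j$. At most $2kD/\Lambda+\sqrt k\le\Delta/(2D)$ indices are
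irregular. Let $S$ be a Sylow $p$-subgroup of $C$, so that $P\le S$. We write
$[Y,{}_tS]$ for the $t$-fold commutator.

\step{Step 3. The following hold for $i,j,t\ge0$.}
\begin{enumerate}
\item[(a)] $N_{i+t+\Delta}\le[N_i,{}_tS]\le N_{i+t-\Delta}$ and
$[N_i,N_j]\le N_{i+j-2\Delta}$.
\item[(b)] If $Y\trianglelefteq G$ covers $N_i/N_{i+1}$ and $i$ is regular,
then $N_i\le Y$.
\item[(c)] If $i$ is regular and $u\in N_i\setminus N_{i+1}$, then
$\log|\bC_G(u)|\le\log|G:N_i|+\Delta$.
\end{enumerate}

Let $P_{j+1}<N_i\le P_j$. We always have $[N_i,S]\ge P_{j+2}\ge N_{i+2D}$ and
$[N_i,{}_DS]\le N_{i+1}$. If $i$ is regular, all chief factors of
$P_j/P_{j+2}$ are good. So $C$ induces a $p$-group on this section, and $S$
induces the same group. No $G$-section of length $2$ in it is centralized by
$C$, since $\bar G$ would have $q^{1/4}>\Lambda+1$ orbits or more on it. Hence
$[N_i,S]=N_{i+1}$ for regular $i$.

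This proves (b), because $S$ acts nilpotently, and also the first part of
(a). The second part follows from $N_{t+\Delta}\le\gamma_t(S)$ and
$[N_i,\gamma_t(S)]\le[N_i,{}_tS]$.

For (c), pass from $G/N_j$ to $G/N_{j+1}$ for each $j>i$. The centralizer of
$u$ keeps its order unless the preimage of the class of $u$ splits. In that
case its order grows by a factor of at most $2^D$, and a new class appears in
$N_i\setminus N_{i+1}$. This happens at most $\sqrt k$ times.

\medskip
Put $h=\lfloor n/20\rfloor$. The section $A_0=N_h/N_{2h-2\Delta}$ is abelian.
Put $e=\ell(A_0/pA_0)$ and $m=n/e$. Lemma \ref{lem:exp}, with $j$ minimal such
that $p^j\ge(\log k)^3$, gives
\begin{equation}\label{eq:m}
m\ll1+\log\log k/\log p .
\end{equation}

\step{Step 4. If $m$ is large, there is $e_1=e-O(\Delta)\le e$ such that
$N_{i+e_1+O(\Delta)}\le N_i^p\le N_{i+e_1}$ for $2h\le i\le15h$.}
By Step 3(b), there is $i'=h+e+O(\Delta)$ such that $N_h^p\ge N_{i'}$ and
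$N_h^p/N_{i'}$ has only irregular factors. Thus
$[N_h^p,{}_\Delta S]\le N_{i'}$. On $A_0$, taking $p$th powers commutes with
taking commutators with $S$. Let $3\Delta\le t\le h/2$. Modulo
$N_{2h-2\Delta}$, Step 3(a) places $N_{h+t}^p$ between the two groups
$[N_h^p,{}_{t\pm\Delta}S]$, and hence between the groups
$N_{h+t+e\pm O(\Delta)}$. By Step 3(b) these inclusions hold in $G$. Now
repeat the argument a bounded number of times, starting each time from the last
index reached.

\medskip
\step{Step 5. A family of windows.}
Let $V=A/B$ be an abelian $G$-section of $P$. Let $E\le V$ be an elementary
abelian $G$-subgroup of length $\ell$, where $e/2\le\ell\le e$. By
\eqref{eq:m}, $\ell\ge k/(\log k)^3$. We use the notation of Section
\ref{sec:count}.

For a $p'$-element $s$, put $f_b(s)=\dim\bC_{U_b}(s)$ if $U_b$ is good, and
$f_b(s)=\dim U_b$ otherwise. These weights depend only on the class of $s$ in
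$\bar G$. Put $f(s)=\sum_bf_b(s)$. Among the at most $D$ classes of Step 2,
call \emph{dense} those with $f(s)\ge\ell/(10D)$. For these,
$\dim\bC_E(s)\ge0.99f(s)$. Let $\mathcal B$ be the set of $b$ such that $U_b$
is very good and $f_b$ vanishes on the remaining classes of Step 2. Then
$|\mathcal B|\ge0.8\ell$.

Let $s$ be dense, and let $j\ge0$ with $p^j\le\sqrt\ell$. Cut
$\{1,\dots,\ell\}$ into $3p^j$ intervals, each of weight within $2D$ of
$f(s)/(3p^j)$. Join each interval to the next one, if there is one. This gives
a family $\cW_j(s)$ of $3p^j$ windows. It is the union of two families of
disjoint windows, and
\begin{equation}\label{eq:thin}
\dim\bC_W(s)\le0.9\,p^{-j}\dim\bC_E(s)\qquad(W\in\cW_j(s)).
\end{equation}
If $s=x_{p'}$ is dense, put
\[
\Sigma(x)=\sum_j\sum_{W\in\cW_j(s)}(|\bC_W(x)|-1),
\]
and put $\Sigma(x)=0$ otherwise. We claim that
\begin{equation}\label{eq:lower}
\EE\Sigma\gg e/D,\qquad\text{and}\qquad
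\EE\Sigma\gg e\log k/\log p\quad\text{if }p\le D^3.
\end{equation}

For $b\in\mathcal B$, lift the vector $u\in U_b$ of Step 2 to $E_b$. Let
$G_{b,t}$ be the stabilizer of this lift modulo $E_{b+t+1}$. Let $b+t(s,j,b)$
be the last index of the window of $\cW_j(s)$ whose first interval contains
$b$. By \eqref{eq:burn},
\[
\EE\Sigma\ge\sum_{j}\sum_{b\in\mathcal B}\sum_{s\text{ dense}}
\Pr\bigl(\bar x_{p'}\in s\bigm|x\in G_{b,t(s,j,b)}\bigr).
\]
Each probability depends only on the image of $G_{b,t}$ in $\bar G_u/R_u$. For
$s=1$ it is at least $1/D$, which proves the first bound.

Put $I_j=[\ell p^{-j}D^{-3},\,\ell p^{-j}D^4]$, and fix $j$ and $s$. At most
$3\ell/D^3+3\sqrt\ell$ indices $b$ have $t(s,j,b)$ below $I_j$. At most
$2p^j/D^4$ windows are longer than $\ell p^{-j}D^4$, and each has weight at
most $\ell D/p^j$. So at most $2\ell/D^3$ indices $b$ with $f_b(s)>0$ have
$t(s,j,b)$ above $I_j$. Thus, for each $j$, all but $o(\ell)$ indices $b$
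satisfy $t(s,j,b)\in I_j$ for every dense $s$ with $f_b(s)>0$.

For fixed $b$, the image of $G_{b,t}$ in $\bar G_u/R_u$ decreases with $t$, so
it changes at most $\log D$ times. It is therefore constant on $I_j$ for all
but $O((\log D)^2)$ values of $j$. If $p\le D^3$, there are
$\gg\log k/\log p\gg\log k/\log\log k$ values of $j$ in all. So for most pairs
$(j,b)$, all the relevant probabilities are computed in one group, and they
add up to $1$. This proves \eqref{eq:lower}.

\step{Step 6. We have $p\le D^3$ and $\log|P|\ll mk(\log p)/p$.}
Let $s=x_{p'}$ be dense, and let $p^a$ be the order of $x_p$ modulo $A$. Call
a window $W$ \emph{full} if $|\bC_W(x)|\ge|\bC_V(x)|/k^{10}$. Since
$\dim\bC_E(s)/p^j\gg\sqrt\ell/D$, it follows from \eqref{eq:jordan} and
\eqref{eq:thin} that $\cW_j(s)$ has no full window when $j\ge a$. Let $\nu(x)$
be the total number of full windows in the families $\cW_j(s)$. By
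\eqref{eq:basic},
\begin{equation}\label{eq:upper}
\Sigma(x)\le\bigl(\nu(x)p^{-a}+k^{-9}\bigr)|\bC_G(x)|.
\end{equation}
As $\nu(x)\le6p^{a-1}$ and $p\le k^6$, we get $\EE\Sigma\ll k/p$. Take
$V=E=A_0/pA_0$. The first bound in \eqref{eq:lower} gives $p\le D^3$. The
second, with \eqref{eq:index}, gives the bound on $\log|P|$.

\medskip
The theorem follows if $m$ is bounded. So assume that $m$ exceeds a large
constant. Then $m\log p\ll\log\log k$ by \eqref{eq:m}. If
$p>\eta_0\log\log k$, Step 6 gives $\log|P|\ll k$, and we are done.

\step{Step 7. Final step.}
Let $p\le\eta_0\log\log k$, where $\eta_0=\alpha/24$. Put
$J=\lceil2\log_pm\rceil+1$. If $p>\sqrt m$, then $J\le5$. Otherwise
$pJ\ll\sqrt m\log m$. In both cases $4^{pJ}\le(\log k)^{\alpha/2}$. Put
\[
\Gamma_t=N_{\lceil te_1\rceil+2\Delta},\quad
M=\lceil3h/e_1\rceil,\quad r=2J+3,\quad
d=e_1\log_pq,\quad\epsilon=\Lambda^{-1/3}.
\]
Condition \ref{cond} holds by \eqref{eq:index} and Steps 3 and 4. For part
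(c), a subgroup with image of order greater than $2^\Delta$ has an element in
$N_i\setminus N_{i+1}$ for a regular $i$ in the relevant range. We apply Step
5 to
\[
V=\Gamma_{M-1}/\Gamma_{M+2},\qquad E=\Gamma_{M+1}/\Gamma_{M+2}.
\]

Let $x$, $s$ and $a$ be as in Step 6. Put $j_0=\max(a-J,0)$ and
$y=x^{p^{j_0}}$. As $\Gamma_{M-1}$ centralizes $L$, the element $y^{p^J}$ acts
on $L$ as a generator of $\langle s\rangle$. By taking $p$th powers, the fixed
spaces of $s$ on $\Gamma_t/\Gamma_{t+1}$ and on $E$ have the same dimension up
to $O(\epsilon d)$. Hence $\theta(y^{p^J},0)\gg D^{-2}$.

Apply Proposition \ref{prop:fixed} $J$ times. We obtain
$\theta(y,2J)\ge\theta_*$, where $\log(1/\theta_*)\ll4^{pJ}\log D$. Thus
$\theta_*=\Lambda^{-o(1)}$, and the hypothesis on $\epsilon$ holds at each
stage. The kernel of $p^{2J}$ on $\cG_t$ contains
$\Gamma_{t+3}/\Gamma_{t+r}$ with index $p^{O(\epsilon d)}$. Choosing a
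suitable $t\in(M-1,M]$, we conclude that
\begin{equation}\label{eq:big}
\log_p|\bC_V(y)+E:E|\ge\theta_*d/2\ge\ell/\Lambda .
\end{equation}

Suppose that $W_i=B_i/B_i'$, for $1\le i\le l$, are disjoint full windows,
numbered from the bottom. Let $K_i$ be the kernel of $(x-1)^i$ on $V$, and put
$B_0=0$. We claim that $|K_i+B_i:B_i|\le k^{10i}$. By induction, a subgroup of
index at most $k^{10(i-1)}$ in $K_i$ is mapped by $x-1$ into
$B_{i-1}\le B_i'$. Its image in $V/B_i'$ lies in $\bC_{V/B_i'}(x)$, which has
order at most $k^{10}|\bC_{W_i}(x)|$. This proves the claim.

If $a\le J$, then $y=x$, and one full window would contradict \eqref{eq:big}.
Let $a>J$. We have $(x-1)^{p^{j_0}}\equiv y-1$ modulo $p$, and $p^3V=0$. So
$\bC_V(y)\le K_l$ for $l=3p^{j_0}$. Each $\cW_j(s)$ has at most $3\sqrt\ell$
members, so by \eqref{eq:big} it cannot contain $3p^{j_0}$ disjoint full
windows. It therefore has at most $6p^{a-J}$ full windows. Summing over $j<a$,
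we find in both cases that
\[
\nu(x)\le6(J+1)p^{a-J}\ll p^a/(pm).
\]
By \eqref{eq:lower} and \eqref{eq:upper}, $e\log k/\log p\ll k/(pm)$. Since
$n=em$, it follows from \eqref{eq:index} that $\log|P|\ll k(\log p)/p$.
\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $p$ divides $|G|$. Let $O$ be as in Proposition
\ref{prop:red}, so that $k(G/O)\le k$. If $k$ is bounded, then so is $|G|_p$,
by Landau's theorem. Otherwise, Lemma \ref{lem:top} shows that Theorem
\ref{thm:main} applies to $G/O$ and $P=\bF(G/O)$. Moreover,
\[
\log|G|_p\le\log|P|+(\log k)^5+O\bigl(\sqrt k(\log k)^3\bigr).
\]
This gives (a). If $C$ is large enough, the hypothesis of (b) implies
$p\le\eta_0\log\log k$. Then $d\log p\ll k(\log p)/p$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Landau's theorem we may assume that $k=k(G)$ is large. Put $F=\bF(G)$. By
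Lemma \ref{lem:top}, $\log|G:F|\le(\log k)^5$. Counting orbits, each chief
factor $U$ in $F$ has $\log|U|\le(\log k)^6$. Counting classes in $F$ gives
$k\ge\prod_p(\ell(\bO_p(G))+1)$. So at most $\log k$ primes divide $|F|$, and
at most one of them has $\ell(\bO_p(G))>\sqrt k$. Thus
$\log|\bO_{p'}(F)|\le\sqrt k(\log k)^7$ for a suitable prime $p$. Now apply
Theorem \ref{thm:main} to $G/\bO_{p'}(F)$ and the image of $F$.
\end{proof}

\begin{rem}
We do not obtain Theorem \ref{thmA} for arbitrary blocks. There the count in
Step 5 would have to be restricted to the elements that are regular for a
cocycle. Nor do we decide whether $k(G)/\log|G|$ tends to infinity, or prove
Bertram's proposed inequality $k(G)>\log_3|G|$ (see \cite{BMT}). The proof of
Theorem \ref{thm:main} shows where a further gain is needed: for a fixed prime
$p$, when most chief factors are the modules of Theorem \ref{thm:linear} and
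their order is at least a fixed power of $k(G)$.
\end{rem}

\end{document}
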